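\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\tR}{\widetilde{\mathbb R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\s}{\mathfrak s}
\newcommand{\tKO}{\widetilde{KO}}

\title[Periodic families of exotic diffeomorphisms]{Periodic families of exotic diffeomorphisms and psc metrics in dimension four}
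\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kang, Park and Taniguchi proved that every $\F_2$-homology $4$-sphere has an exotic diffeomorphism, which moves every component of the space of positive scalar curvature metrics. We extend both statements from $\pi_0$ to $\pi_k$ for all $k\equiv0,1,2,7\pmod 8$ other than $k=7$, with elements of order four when $k\equiv 2$. We also enlarge the class of manifolds to one containing all spin $4$-manifolds with $b_2=0$, all oriented products $S^1\times Y^3$, and $\Sigma_g\times S^2$ for $g\geq1$. In particular, the $4$-torus has an exotic diffeomorphism. We also show that $B\Diff_\partial(D^4)$ has nonzero mod $2$ homology in every degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth $4$-manifold. A nontrivial element of $\pi_k\Diff(X)$ is \emph{exotic} if it dies in $\pi_k\Homeo(X)$; for $k=0$ one speaks of an exotic diffeomorphism. The first closed simply connected examples are due to Ruberman \cite{Rub98}. In higher degrees, Watanabe \cite{Wat18} found exotic elements of infinite order for $S^4$, and Auckly--Ruberman \cite{AR25} found exotic families on large connected sums. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM26} obtained exotic diffeomorphisms of closed aspherical $4$-manifolds from the Davis reflection trick.

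An exotic diffeomorphism of $S^4$ was announced by Gabai--Gay--Hartman \cite{GGH25}. Using an invariant of Lin--Mukherjee \cite{LM25}, Kang--Park--Taniguchi \cite[Theorem~1.1]{KPT26} then proved that every $\F_2$-homology $4$-sphere $X$ has an exotic diffeomorphism, and that the space $\cR_+(X)$ of positive scalar curvature (psc) metrics is empty or disconnected. We show that their diffeomorphism is the first member of an $8$-periodic family, and that the whole family survives in many more manifolds.

Call a closed connected oriented smooth $4$-manifold $X$ \emph{admissible} if it has a real line bundle $l$, regarded as a local system with holonomy in $\{\pm1\}$, such that
\[
w_1(l)^2=w_2(X)\qquad\text{and}\qquad H^2(X;l)=0 .
\]
Spin manifolds with $b_2=0$, and in particular $\F_2$-homology spheres, are admissible with $l$ trivial. By the K\"unneth formula, so are $S^1\times Y$ for every closed connected oriented $3$-manifold $Y$, and $\Sigma_g\times S^2$ for every genus $g\geq1$: pull back a nontrivial line bundle from the first factor. Connected sums of admissible manifolds are admissible.

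\begin{thm}\label{thm:main}
Let $k\geq0$ satisfy $k\equiv0,1,2,7\pmod 8$ and $k\neq7$. There is a cyclic subgroup $T_k\subset\pi_k\Diff_\partial(D^4)$, of order four if $k\equiv2\pmod8$ and of order two otherwise, such that the following hold for every admissible $X$ and every smooth embedding $D^4\subset X$.
\begin{itemize}
\item Extension by the identity embeds $T_k$ in the kernel of $\pi_k\Diff(X)\to\pi_k\Homeo(X)$.
\item For every $g\in\cR_+(X)$, the orbit map $f\mapsto f^*g$ induces an injection $T_k\to\pi_k(\cR_+(X),g)$.
\end{itemize}
\end{thm}

The theorem of Kang--Park--Taniguchi is the case where $k=0$ and $X$ is an $\F_2$-homology sphere. Already for $k=0$ we obtain a statement that appears to be new.

\begin{cor}
Each of the manifolds $S^1\times Y$ and $\Sigma_g\times S^2$ above has an exotic diffeomorphism supported in a ball. In particular, the standard $T^4$ has one.\qed
\end{cor}

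For the sphere, the second assertion gives the following.

\begin{cor}\label{cor:S4}
Let $k>0$ be as in Theorem~\ref{thm:main}. Then $\pi_k$ of every component of $\cR_+(S^4)$ contains an element of order two, and an element of order four if $k\equiv2\pmod 8$.\qed
\end{cor}

By \cite[Theorem~1.4 and Lemma~5.11]{KPT26}, every component of $\cR_+(S^4)$ has nontrivial fundamental group, and the round component has a nontrivial homotopy group somewhere between degree $k$ and roughly $2k$, for each $k\ge2$. That argument does not locate any degree above one. Corollary~\ref{cor:S4} gives explicit degrees of density one half, for all components.

In higher dimensions, results of this kind begin with Hitchin \cite{Hit74}; see also \cite{BERW17}. The closest to ours are those of Crowley--Schick \cite{CS13} and Crowley--Schick--Steimle \cite{CSS18}, who construct $8$-periodic elements of order two in $\pi_*\Diff_\partial(D^n)$ for $n\geq6$ that act nontrivially on psc metrics. Their elements come from exotic spheres and are detected by the index of the Dirac operator. That index vanishes on our families.

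Our construction also produces homology in every degree.

\begin{thm}\label{thm:homology}
The Pontryagin ring $H_*(B\Diff_\partial(D^4);\F_2)$ contains a polynomial algebra with one generator in each degree $2^r-1$, $r\geq1$. In particular, it is nonzero in every degree.
\end{thm}

Here is the plan of the proof. The exotic diffeomorphism of $S^4$ in \cite{KPT26} is an involution, so it gives a map $\R P^2\to B\Diff_\partial(D^4)$. The action of the little discs operad extends this map over $\Omega^4\Sigma^4\R P^2$. Four suspensions are enough for the Adams self-map of the Moore space to exist, and its iterates produce the groups $T_k$. The idea of propagating a class of order two by an iterated loop structure and Toda brackets is taken from \cite{CSS18}.

To detect these classes we use Nakamura's $\Pin^-(2)$-monopole equations, which are twisted by $l$ and retain a $\Z/4$-symmetry \cite{Nak13}. He already exploited the vanishing of $H^2(X;l)$ for $T^4$ and $T^2\times S^2$. As in \cite[Section~5.2]{KPT26}, we take the $KO$-degree of the Bauer--Furuta map. The main step, Proposition~\ref{prop:computation}, computes this degree over all of $\Omega^4\Sigma^4\R P^2$: a $2$-adic logarithm of it is the additive extension of the generator of $\tKO(\R P^2)$. This needs a connected sum formula in which the monodromy permutes the summands, which we prove. The one result we import from \cite{KPT26} is their computation for the involution, stated below as Theorem~\ref{thm:KPT}.

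\subsection*{Questions}
Our method says nothing about $\C P^2$ or $S^2\times S^2$, which are not admissible. It also leaves open the remaining degrees.

\begin{question}
Does Theorem~\ref{thm:main} hold for $k=7$? Is $\pi_k\cR_+(S^4)$ nontrivial for every $k$?
\end{question}

\subsection*{Organization}
Section~\ref{sec:degree} defines the invariant, and Section~\ref{sec:gluing} proves the connected sum formula. Section~\ref{sec:family} constructs the family over $\Omega^4\Sigma^4\R P^2$ and computes its invariant. Section~\ref{sec:proofs} proves the main theorems.

\subsection*{Notation}
We write $G=\langle j\rangle\subset\Pin(2)$ for the cyclic group of order four, $\tR$ for the sign representation of $G$ or $\Pin(2)$, and $\Z_2$ for the $2$-adic integers. For a finite complex $B$ we put $KO(B)_2=KO(B)\otimes\Z_2$, and similarly for other groups. We set $P=\R P^2$ and let $L$ be the tautological line bundle on $P$ or on $\R P^1=S^1$. Our model for $\Diff_\partial(D^4)$ is the group $\cD$ of diffeomorphisms of $\R^4$ supported in $D^4$. The fiberwise one-point compactification of a vector bundle $V$ is $V^+$.

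\section{The monopole class and its $KO$-degree}\label{sec:degree}

\subsection{The twisted monopole map}
Let $X$ be admissible. Since $w_1(l)^2=w_2(X)$, the oriented frame bundle of $X$ has a lift $\s$ to the group $\Spin(4)\times_{\{\pm1\}}G$ such that $l$ is associated with $\tR$; see \cite[Sections~3 and~4]{Nak13}. We fix such a lift. It has spinor bundles $S^\pm$ and a Dirac operator $D$. The central element $j$ acts on $S^\pm$ as a complex structure commuting with $D$. The complex index of $D$ is $-\mathrm{sign}(X)/8$. This is zero, because the signature can be computed with coefficients in $l$.

Forms with values in $l$ act on spinors by Clifford multiplication, in place of the usual imaginary-valued forms, and this action anticommutes with $j$. Define $q\colon S^+\to\Lambda^+\otimes l$ by $\langle\omega,q(\psi)\rangle=\langle\omega\cdot\psi,\psi\rangle$. Then $q(j\psi)=-q(\psi)$, and $|q(\psi)|^2=c|\psi|^4$ for a universal constant $c>0$. Over a ball, all of this is ordinary Seiberg--Witten theory for a spin structure. Hence for $b\in\Omega^1(l)$ we have the Weitzenb\"ock formula
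\begin{equation}\label{eq:W}
(D+b\,\cdot)^*(D+b\,\cdot)=\nabla_b^*\nabla_b+\tfrac14\scal+(d^+b)\cdot{}.
\end{equation}

For a pseudodifferential operator $T\colon\Omega^+(l)\to\Omega^1(l)$ of order $-1$, set
\[
\mu_T\colon L^2_4(S^+)\longrightarrow L^2_3(S^-),\qquad \mu_T(\psi)=D\psi+T(q(\psi))\cdot\psi .
\]
This is a $G$-equivariant compact perturbation of $D$.

\begin{lem}\label{lem:bound}
Suppose that $d^+T=\rho+K$, where $\rho\geq0$ is a smooth function and $K$ is bounded from $L^1$ to $C^0$, with norm $\|K\|$. Then every zero $\psi$ of $\mu_T$ satisfies
\begin{equation}\label{eq:energy}
\int\Bigl(\tfrac14\scal\,|\psi|^2+c\rho|\psi|^4\Bigr)\leq c\,\|K\|\,\|\psi\|_{L^2}^4 .
\end{equation}
Moreover, a set of zeros that is bounded in $L^2$ is bounded in $L^2_4$, uniformly for compact families of data.
\end{lem}

\begin{proof}
Zeros are smooth by elliptic regularity. Put $b=Tq(\psi)$. By \eqref{eq:W},
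\[
0=\langle\nabla_b^*\nabla_b\psi,\psi\rangle+\tfrac14\scal\,|\psi|^2+c\rho|\psi|^4+\langle Kq(\psi),q(\psi)\rangle .
\]
Integration gives \eqref{eq:energy}. If $\|\psi\|_{L^2}$ is bounded, then so is $\|Kq(\psi)\|_{C^0}$, and the same identity gives $d^*d|\psi|^2\leq C|\psi|^2$. The mean value inequality then bounds $\psi$ in $C^0$. Thus $b$ is bounded in $L^p_1$ for all finite $p$, and bootstrapping in $D\psi=-b\cdot\psi$ finishes the proof.
\end{proof}

A \emph{triple} $(V,W,f)$ over a finite complex $B$ consists of complex vector bundles $V,W$ of equal rank, on which $j$ acts as the complex structure, and a fiberwise based $G$-map $f\colon V^+\to W^+$ preserving the zero section. \emph{Stable classes} of triples are taken up to complex isomorphism, homotopy, and smash product with the identity of a complex bundle. A stable class is \emph{constant} if it is pulled back from a point. We write $1$ for the class of the identity.

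We use finite-dimensional approximation in the following standard form; see \cite[Section~2]{BF04} and \cite[Section~2.2]{Tom25}. Take a family of $G$-equivariant compact perturbations of complex Fredholm operators of index zero, with no zeros on the boundary of a bounded convex invariant neighborhood of the zero section. It determines a stable class. This class is unchanged by homotopies with no zeros on the boundary, and by changes of neighborhood that keep the same zeros inside. Direct sums correspond to smash products.

By a \emph{family} $E\to B$ we mean a bundle whose structure group is the group of automorphisms of $(X,\s)$. In Section~\ref{sec:gluing} the fiber will be a finite disjoint union of admissible manifolds. Choose fiberwise metrics. Since $H^2(X;l)=0$, the operator $d^+$ has right inverses $\Gamma$ of order $-1$, for instance $(d^+)^*(d^+(d^+)^*)^{-1}$. The zero set of $\mu_\Gamma$ is bounded, by Lemma~\ref{lem:bound} with $\rho=1$ and $K=0$.

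\begin{defn}
The \emph{monopole class} $BF(E)$ is the stable class of $\mu_\Gamma$ on a neighborhood containing all its zeros. When $B$ is a point we write $BF(X)$.
\end{defn}

Metrics form a convex set, as do right inverses for a given metric. So $BF(E)$ is independent of these choices, and it is natural under pullback. If it is represented by $(V,W,f)$, then $V-W\in K(B)$ is the index of the family of Dirac operators, which we denote by $\mathrm{ind}(E)$.

\begin{lem}\label{lem:psc}
If $E$ has a fiberwise psc metric, then $BF(E)=1$.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, the only zero of $\mu_{t\Gamma}$ for $0\le t\le1$ is $\psi=0$. At $t=0$ we get $D$, which is therefore injective, and hence an isomorphism.
\end{proof}

\begin{rem}\label{rem:usual}
For a spin family with fiber $S^4$, the construction is $\Pin(2)$-equivariant, with $V$ and $W$ quaternionic. It agrees with the usual families Bauer--Furuta invariant, normalized as in \cite{KPT26}. Indeed, let $\Gamma$ be the inverse of $d^+$ on $\ker d^*$. In the usual map $(D\psi+b\cdot\psi,\ d^+b-q(\psi))$, deform $b$ linearly to $\Gamma q(\psi)$ in the first component. This does not change the zero set. Then scale $q(\psi)$ to zero in the second component. The zero set stays bounded, and we end at the direct sum of $\mu_\Gamma$ and the isomorphism $d^+$.
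\end{rem}

\subsection{The $KO$-degree}
The isotypical decomposition gives
\[
KO_G(B)=KO(B)\oplus KO(B)\cdot\tR\oplus K(B),
\]
where $j^2$ acts by $-1$ on the last summand. The Adams operation $\psi^3$ preserves the three summands. For $x\in KO_G(B)$, let $x_-\in KO(B)$ be the coefficient of $\tR$, and let $\bar x\in KO(B)$ be the class obtained by forgetting the action. Both operations commute with $\psi^3$.

A complex bundle of rank $4N$ with trivialized determinant has a Thom class $U$ in $KO_G$, because $G\subset SU(4N)\subset\Spin(8N)$ \cite{Ati68}. These classes are multiplicative. Changing the trivialization by an element of $H^1(B;\Z)$ multiplies $U$ by the corresponding real line bundle, with trivial $G$-action.

Suppose that $\mathrm{ind}(E)=0$. Represent $BF(E)$ by a triple $(V,W,f)$ in which $V$ and $W$ are bundles of this kind, and define the \emph{degree} $d(E)\in KO_G(B)$ by
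\[
f^*U_W=d(E)\,U_V .
\]
It is well defined if $H^1(B;\Z)=0$, and in general up to multiplication by a real line bundle. When $f$ is a self-map, any Thom class of $V$ can be used to compute it.

The dimension of $d(X)\in RO(G)$ is the ordinary degree of a map that commutes with $-1$ and fixes $0$ and $\infty$. So it is odd, and $d(X)$ is a unit of the local ring $RO(G)_2$. For connected $B$ with $H^1(B;\Z)=0$, we set
\[
\delta(E)=d(E)\,d(X)^{-1}\in KO_G(B)_2,\qquad y(E)=-\delta(E)_-\in\tKO(B)_2 .
\]
The class $y(E)$ is also well defined for $B=S^1$, since $L$ acts trivially on $\tKO(S^1)$.

\begin{lem}\label{lem:trivial}
Let $E\to S^m$ be a family, with $m\geq1$. Suppose that $E$ is trivial as a smooth bundle, or that it has a fiberwise psc metric. Then $y(E)=0$. If $m\geq2$, then $BF(E)$ is constant.
\end{lem}

\begin{proof}
The psc case is Lemma~\ref{lem:psc}. Suppose that the smooth bundle is $X\times S^m$. Lifts of its vertical frame bundle form a torsor over $H^1(X\times S^m;G)$. For $m\geq2$ this group is $H^1(X;G)$, so $E$ is the product family.

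For $m=1$, the family is the mapping torus of an element $\gamma\in G$ acting on $\s$. Write $d(X)=n_0+n_1\tR+n_2\C$, where $n_0+n_1$ is odd. We obtain $d(E)$ by replacing each representation with its mapping torus under $\gamma$. Over $S^1$, complex line bundles are trivial and $2L=2$. So $d(E)=d(X)$ if $\gamma=\pm1$ or $n_1$ is even. Otherwise $n_0$ is even, and $d(E)=n_0+n_1L\tR+n_2\C=L\,d(X)$. In all cases $\delta(E)\in\{1,L\}$, so $y(E)=0$.
\end{proof}

\section{A connected sum formula with permuted summands}\label{sec:gluing}

Fix an embedding $D^4\subset X$. Admissibility does not depend on the orientation, so we may assume that the embedding preserves it. Identify $\s$ near $D^4$ with the structure induced by the spin structure. Each element of $\cD$ has a unique lift to $\s$ that is the identity outside $D^4$. Thus a disc bundle with structure group $\cD$ determines a family with fiber $X$, and also a spin family with fiber $S^4=D^4\cup D^4_\infty$.

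Let $p\colon\widetilde B\to B$ be a finite covering of finite complexes. The \emph{norm} $N_p(V,W,f)$ of a triple over $\widetilde B$ is the triple over $B$ whose fiber at $b$ is $(\bigoplus V_x,\bigoplus W_x,\bigwedge f_x)$, with $x$ running over $p^{-1}(b)$.

Let $\Delta\to\widetilde B$ be a disc bundle with structure group $\cD$, and let $S\to\widetilde B$ be the associated family of spheres. Suppose we are given little discs $D_x\subset D^4$, that is, images of $D^4$ under a dilation and a translation, depending continuously on $x\in\widetilde B$. Assume that the discs over each point of $B$ have disjoint interiors. Let $E\to B$ be the family whose fiber at $b$ is obtained from $X$ by replacing $D_x$ with $\Delta_x$ for all $x\in p^{-1}(b)$.

\begin{thm}\label{thm:gluing}
We have $BF(E)=BF(X)\wedge N_pBF(S)$.
\end{thm}

The connected sum formula for a single manifold is due to Bauer \cite{Bau04}, and Tomlin \cite{Tom25} proved it for two $\mathrm{spin}^c$ families glued along a section. We need the twisting by $l$, the $G$-action, and the covering $p$, so we give a proof. The rotation in Step 3 is Bauer's device.

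\begin{proof}
Let $M\to B$ be the family with fibers $X\sqcup\bigsqcup_{x\in p^{-1}(b)}S_x$. Its monopole class is the right-hand side. All constants below are uniform over the compact base $B$.

\emph{Step 1: metrics.} For each $x$, mark the center of $D_x\subset X$ and the center of $D^4_\infty\subset S_x$. Then $E$ is obtained from $M$ by taking connected sums at these pairs of points. Choose a fiberwise metric $g_0$ on $M$ for which the marked points are the centers of disjoint Euclidean coordinate balls of radius $2$. In these balls put $t=-\log r$, where $r$ is the radius. Call the complement of the unit balls the \emph{body}.

For $\ell\geq5$, choose a metric $g_\ell$ conformal to $g_0$ as follows. On the body it is independent of $\ell$. On each \emph{neck} $\{0\leq t\leq2\ell\}$ it is the cylindrical metric $r^{-2}g_0$. On each \emph{cap} $\{t\geq2\ell\}$ it is isometric to a fixed rotationally symmetric psc ball. There is an $\epsilon>0$, independent of $\ell$, such that $\scal\geq4\epsilon$ outside the body.

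Cut every neck at $t=\ell$. In each pair of necks, reglue the two halves attached to the body to each other, and likewise the two halves attached to caps. The result is a family $M'$, which is the disjoint union of $E$ and a family of psc spheres. By Lemma~\ref{lem:psc}, $BF(M')=BF(E)$. It remains to prove that $BF(M)=BF(M')$.

\emph{Step 2: an approximate right inverse.} Let $\Gamma$ be a right inverse of $d^+$ on $(M,g_0)$. By conformal invariance it is also one for $g_\ell$. Choose functions $\rho,\chi\colon M\to[0,1]$ equal to $1$ on the body, such that $\rho=0$ for $t\geq1$, $\chi=1$ for $t\leq\ell-3$, $\chi=0$ for $t\geq\ell-2$, and $|d\chi|_{g_\ell}\leq2$. Put $\Gamma_\ell=\chi\Gamma\rho$. Then
\[
d^+\Gamma_\ell=\rho+K_\ell,\qquad K_\ell\,\omega=\bigl(d\chi\wedge\Gamma(\rho\omega)\bigr)^+ .
\]
The kernel of $\Gamma$ is smooth off the diagonal. Hence $|\Gamma(\rho\omega)|_{g_0}\leq C\|\omega\|_{L^1(g_\ell)}$ on $\{t\geq2\}$, with $C$ independent of $\ell$. On the necks, the $g_\ell$-norm of a $1$-form is $e^{-t}$ times its $g_0$-norm. Therefore
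\begin{equation}\label{eq:small}
\|K_\ell\|\leq C'e^{-\ell}
\end{equation}
as an operator from $L^1(g_\ell)$ to $C^0(g_\ell)$. The operator $\Gamma_\ell$ only involves the body and the regions $t\leq\ell-2$. So it is also defined on the cut manifold and on $M'$.

\emph{Step 3: three homotopies.} Identify the two necks of a pair with one oriented cylinder $[0,2\ell]\times S^3$, using $t\mapsto2\ell-t$ and a fixed reflection of $S^3$ on the second neck. The first neck then has the body on its left, and the second has the body on its right. A spinor on the two necks is a pair $(\psi_1,\psi_2)$ of spinors on the cylinder.

For $0\leq\theta\leq\pi/2$, let $R_\theta\in SO(2)$ be the rotation through $\theta$. Let $H^\pm_\theta$ be the space of spinors on the cut manifold which, after $R_\theta$ is applied to $(\psi_1,\psi_2)$ just to the left of each cut, have the required Sobolev regularity across the cut. Since $R_\theta$ commutes with $D$ and $j$, we have $G$-maps $\mu_{\Gamma_\ell}\colon H^+_\theta\to H^-_\theta$. They form a continuous family of compact perturbations of Fredholm operators. To see this, apply on $[\ell-1,\ell]\times S^3$ a rotation whose angle increases from $0$ to $\theta$. This identifies $H_\theta^\pm$ with $H_0^\pm$, changes $D$ by a term of order zero, and leaves the nonlinear term alone.

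The spaces $H_0^\pm$ are the spinors on $M$. Since $R_{\pi/2}(\psi_1,\psi_2)=(-\psi_2,\psi_1)$, the spaces $H_{\pi/2}^\pm$ are the spinors on $M'$, after a change of sign on one half of each psc sphere. The nonlinear term vanishes on those spheres, so the sign does not affect it.

Let $\Gamma'$ be a right inverse of $d^+$ on $M'$. We join $\mu_\Gamma$ to $\mu_{\Gamma'}$ in three stages. First move $T$ linearly from $\Gamma$ to $\Gamma_\ell$ on $(M,g_\ell)$. Then move $\theta$ from $0$ to $\pi/2$. Finally move $T$ linearly from $\Gamma_\ell$ to $\Gamma'$ on $M'$.

\emph{Step 4: control of the zeros.} At every stage, $d^+T=\rho'+sK_\ell$, where $0\leq s\leq1$, $\rho'\geq0$, and $\rho'=1$ on the body. Lemma~\ref{lem:bound} also holds on $H_\theta^+$. Indeed, $Tq(\psi)$ vanishes near the cuts and $R_\theta$ is an isometry, so the boundary terms cancel; near a cut, the mean value inequality is applied to $|\psi_1|^2+|\psi_2|^2$.

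The integrand in \eqref{eq:energy} is at least $\epsilon|\psi|^2$ outside the body, and at least $\epsilon|\psi|^2$ minus a constant on the body. By \eqref{eq:small}, every zero at every stage satisfies
\[
\epsilon\|\psi\|_{L^2}^2\leq C_1+sC_2e^{-\ell}\|\psi\|_{L^2}^4 ,
\]
with $C_1,C_2$ independent of $\ell$. Choose $R$ with $\epsilon R^2=C_1+1$, and then $\ell$ with $C_2e^{-\ell}R^4<1$. No zero has $\|\psi\|_{L^2}=R$. By Lemma~\ref{lem:bound}, there is an $R'$ such that all zeros with $\|\psi\|_{L^2}\leq R$ have $\|\psi\|_{L^2_4}<R'$. So no zero ever lies on the boundary of
\[
\{\psi:\|\psi\|_{L^2}\leq R,\ \|\psi\|_{L^2_4}\leq R'\}.
\]
At the two ends of the homotopy we have $s=0$, so this set contains all the zeros there. Hence $BF(M)=BF(M')$.
\end{proof}

\section{The family over $\Omega^4\Sigma^4\R P^2$}\label{sec:family}

\subsection{The family over $\R P^2$}
We start from the computation of Kang--Park--Taniguchi, in the following form.

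\begin{thm}[\cite{KPT26}]\label{thm:KPT}
There is an orientation-preserving smooth involution $\tau$ of $S^4$ such that, for either spin lift, the $\Pin(2)$-equivariant families Bauer--Furuta invariant of its mapping torus has $KO$-degree
\[
1+(L-1)(1-\tR)\in KO_{\Pin(2)}(S^1).
\]
\end{thm}

To extract this statement, take $\tau$ to be the deck involution for the Cappell--Shaneson knot of \cite[Lemma~4.3]{KPT26}. In the notation of that paper, its equivariant Bauer--Furuta invariant is $\mathrm{id}-e$, by Lemma~3.9 and Corollary~4.16 there. The $KO$-degree of $e$ is $(1-\tR_\tau)(1-\tR_j)$, by the proof of their Lemma~5.4. By their Lemma~3.13, the families invariant is the mapping torus of the equivariant one, and passing to the mapping torus replaces $\tR_\tau$ with $L$.

The map $\pi_0\cD\to\pi_0\Diff^+(S^4)$ is an isomorphism. So $\tau$ defines an element of $\pi_1B\cD$ whose square is trivial, and this loop extends to a based map
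\[
h\colon P\longrightarrow B\cD .
\]
Fix such an extension, and let $S\to P$ be the associated spin family of spheres. Recall that $\tKO(P)\cong\Z/4$ is generated by $L-1$.

\begin{lem}\label{lem:seed}
The class $BF(S)$ is represented by a self-map of a trivial bundle, and
\[
d(S)=1+\varepsilon(L-1)(1-\tR)\qquad\text{for some }\varepsilon\in\{\pm1\}.
\]
\end{lem}

\begin{proof}
Quaternionic bundles over $P$ are trivial. So $BF(S)$ is the restriction of a $\Pin(2)$-equivariant self-map $f$ of $P\times(\mathbb H^{2N})^+$. Let $d\in KO_{\Pin(2)}(P)$ be its degree. It equals $1$ over a point, by the proof of Lemma~\ref{lem:psc}.

The ring $KO_{\Pin(2)}(P)$ is graded mod $2$ by the action of $-1\in\Pin(2)$. The odd irreducible representations are quaternionic, and $\widetilde{KSp}(P)=0$. The even ones are of real type and span the ring $A=RO(O(2))$. Hence $d-1\in\tKO(P)\otimes A$. Restricting characters to $t\in S^1$ gives an exact sequence
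\[
0\longrightarrow\Z\cdot(1-\tR)\longrightarrow A\longrightarrow\Z[t^2+t^{-2}]\longrightarrow0
\]
of free abelian groups.

Restrict the equation $f^*U=dU$ to the zero section. This gives $(d-1)e=0$, where $e$ is the Euler class of $\mathbb H^{2N}$. Therefore $(d-1)e_0=0$, where $e_0$ is the even part of $e$. The character of $e$ on $S^1$ is $(t^{1/2}-t^{-1/2})^{4N}$, so $e_0$ maps to a monic polynomial in $t^2+t^{-2}$. Multiplication by a monic polynomial is injective on $\tKO(P)[t^2+t^{-2}]$. It follows that $d-1=x(1-\tR)$ for some $x\in\tKO(P)$. By Theorem~\ref{thm:KPT} and Remark~\ref{rem:usual}, $x$ is nonzero on $\R P^1$. So $x$ is a generator.
\end{proof}

\subsection{Little discs}
Let $\mathcal C(r)$ be the space of ordered $r$-tuples of little discs in $D^4$ with disjoint interiors. Each point of $\mathcal C(r)$ defines a homomorphism $\cD^r\to\cD$ by insertion. This makes $B\cD$ an algebra over the little $4$-discs operad. Put
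\[
Z_r=\mathcal C(r)\times_{\Sigma_r}P^r,\qquad C=\Bigl(\bigsqcup_{r\geq0}Z_r\Bigr)\Big/\sim,
\]
where the relation deletes discs labeled by the base point. May's approximation theorem \cite{May72} gives a weak equivalence $C\to\Omega^4\Sigma^4P$. Since $C$ is the free algebra on $P$, the map $h$ extends to a map of algebras
\[
H\colon C\longrightarrow B\cD .
\]
Let $E_X\to C$ be the associated family with fiber $X$.

Let $F_n\subset C$ be the image of $Z_0\sqcup\dots\sqcup Z_n$. The spaces $Z_r$ and $F_n$ have the homotopy types of finite complexes, and we treat them as such. We have
\[
F_r/F_{r-1}=\mathcal C(r)_+\wedge_{\Sigma_r}P^{\wedge r}.
\]
Since $P$ is rationally acyclic, so is $F_n$. In particular $H^1(F_n;\Z)=0$. Also $H^1(Z_r;\Z)=0$, because $\pi_1Z_r$ is the finite group $W_r=\{\pm1\}\wr\Sigma_r$. We need the following standard fact, which underlies Snaith's splitting of $C$.

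\begin{lem}\label{lem:inject}
In any cohomology theory, a class on $F_n$ that vanishes on $Z_r$ for all $r\leq n$ is zero.
\end{lem}

\begin{proof}
The map $P_+\to P$ has a stable section. Extended powers are functorial for stable maps \cite[Chapter~VI]{LMS86}, so $(Z_n)_+\to F_n/F_{n-1}$ has a stable section as well. By induction, the class vanishes on $F_{n-1}$, and so it comes from a class on $F_n/F_{n-1}$. The latter vanishes on $Z_n$ and is therefore zero.
\end{proof}

Let $\mathrm{ev}\colon\Sigma^\infty C\to\Sigma^\infty P$ be adjoint to $C\to\Omega^4\Sigma^4P\to\Omega^\infty\Sigma^\infty P$, and put
\[
z=\mathrm{ev}^*(L-1)\in\tKO(C).
\]
The restriction of $z$ to $Z_r$ is a transfer \cite{KP72}. Explicitly, it is the virtual bundle with fiber $\bigoplus_iL_{x_i}-\bigoplus_i\R$ at a configuration with labels $x_1,\dots,x_r$.

\subsection{The degree computation}
With $\varepsilon$ as in Lemma~\ref{lem:seed}, put $u=1-4\varepsilon\in\{-3,5\}$. The $2$-adic logarithm of $u$ is $4$ times a unit. So the series
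\[
\Lambda(y)=-\frac{2\log(1+2y)}{\log u}=-\frac4{\log u}\sum_{i\geq1}\frac{(-2)^{i-1}}{i}\,y^i
\]
has coefficients in $\Z_2$ tending to zero. It converges in every $\Z_2$-algebra that is finitely generated as a module. Its role is to turn norms into transfers, like the $K(1)$-local logarithm of tom Dieck and Rezk \cite{Rez06}. Here this can be checked directly on characters.

\begin{prop}\label{prop:computation}
For every admissible $X$ and every $n$, the family $E_X$ over $F_n$ satisfies
\[
\mathrm{ind}(E_X)=0,\qquad\overline{\delta(E_X)}=1,\qquad\Lambda(y(E_X))=z .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:inject}, it suffices to prove each identity over $Z_r$. Let $p\colon\widetilde Z_r\to Z_r$ be the $r$-fold covering given by choosing one of the discs. Pull $S$ back to $\widetilde Z_r$ using the label of that disc. Theorem~\ref{thm:gluing} gives
\[
BF(E_X|_{Z_r})=BF(X)\wedge N_pBF(S).
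\]
By Lemma~\ref{lem:seed}, this is represented by a self-map, so the index vanishes.

Graded tensor products over the fibers of $p$ define a natural multiplicative norm $N_p$ in $KO_G$-theory; this is Atiyah's power operation \cite{Ati66}, applied to real bundles. If $U$ is a Thom class of $V$, then $N_pU$ is a Thom class of $p_*V$, as one sees on a fiber. If $f^*U=dU$, then $(N_pf)^*N_pU=N_p(d)N_pU$. Hence $\delta(E_X|_{Z_r})=N_p(d(S))$.

The class $d(S)$ is associated with the double cover of $P$ and a virtual representation of $\{\pm1\}\times G$. By Lemma~\ref{lem:seed}, its character $\varphi$ equals $u$ at $(-1,j^{\pm1})$ and equals $1$ everywhere else. So $N_p(d(S))$ is associated with the universal cover of $Z_r$ and a virtual real representation $\Theta$ of $W_r\times G$ with character
\[
\Theta(w,\gamma)=\prod_{\text{cycles $o$ of $w$}}\varphi\bigl(\mathrm{sgn}(o),\gamma^{|o|}\bigr).
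\]
Here $\mathrm{sgn}(o)$ is the product of the signs of $w$ along the cycle $o$.

Let $Q\subset W_r$ be a Sylow $2$-subgroup. Every cycle of an element $w\in Q$ has length one or has even length, and cycles of even length contribute the factor $1$. Let $m(w)$ be the number of cycles of length one with sign $-1$. Then
\[
\Theta(w,\pm1)=1,\qquad\Theta(w,j^{\pm1})=u^{m(w)} .
\]
Consequently $\Theta=1+y(1-\tR)$ on $Q\times G$, where $y\in RO(Q)$ satisfies $1+2y(w)=u^{m(w)}$. Thus $\overline\Theta=1$, and $\Lambda(y)\in RO(Q)_2$ has character $-2m(w)$. This is also the character of the signed permutation representation minus the permutation representation, which is the virtual representation defining $z$.

Characters determine elements of $RO(Q)_2$. So the last two identities hold on the cover of $Z_r$ corresponding to $Q$. That cover has odd degree, and pullback to it is injective on $KO(Z_r)_2$ by the transfer.
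\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{An obstruction for families over spheres}
Let $J$ be the fiber of $\psi^3-1$ on the $2$-completed $KO$-spectrum, and lift the unit of $KO$ to $J$. The Hopf map $\eta$ has order two, so it extends to a stable map $\kappa\colon P\to S^0$. The class $\kappa^*(1)\in\tKO(P)$ is nonzero on $\R P^1$, and we choose the sign of $\kappa$ so that $\kappa^*(1)=L-1$. For $\beta\in\pi_m(C)$, put
\[
\vartheta(\beta)=\kappa\circ\mathrm{ev}\circ\beta\in\pi_m^s .
\]
The image of $\vartheta(\beta)$ in $\pi_mKO$ is $\beta^*z$.

\begin{prop}\label{prop:obstruction}
Let $\beta\in\pi_m(C)$. Suppose that $\beta^*E_X$ is trivial as a smooth bundle, or that it has a fiberwise psc metric.
\begin{enumerate}
\item[(i)] The image of $\vartheta(\beta)$ in $\pi_mKO$ is zero.
\item[(ii)] Let $m\equiv0,3\pmod8$. Suppose that $\beta$ factors through a map $\beta_0\colon S^m\to F$, where $F$ is a connected finite complex, $H^1(F;\Z)=0$, and $\beta_0^*$ vanishes on $\tKO{}^{-1}(F)$. Then the image of $\vartheta(\beta)$ in $\pi_mJ$ is zero.
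\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:trivial} and Proposition~\ref{prop:computation}.

For (ii), the map $F\to C$ lands in some $F_n$, so the identities of Proposition~\ref{prop:computation} hold over $F$. Let $Y=F\cup_{\beta_0}e^{m+1}$, and let $\pi\colon Y\to S^{m+1}$ collapse $F$. By the hypothesis on $\beta_0$, the map $\pi^*$ is injective on $\tKO(S^{m+1})_2$. We will extend $z$ to a $\psi^3$-invariant class on $Y$.

Represent the monopole class over $F$ by a self-map $f$ of a trivial bundle. By Lemma~\ref{lem:trivial}, after stabilization there are isomorphisms of the source and target over $S^m$ that carry $\beta_0^*f$ to a map homotopic to a constant family. Use these isomorphisms as clutching functions, and use the homotopy to extend $f$ over the new cell. We get a triple over $Y$ whose bundles are pulled back from $S^{m+1}$. After a further stabilization it has the form $(\C^{4N},\pi^*\xi,f')$. Since $m\geq3$, the determinant of $\xi$ is trivial. So $f'$ has a degree $d'$, and $\delta'=d'\,d(X)^{-1}$ extends $\delta(E_X)$.

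Define the cannibalistic class $\rho^3$ by $\psi^3U_\xi=\rho^3(\xi)U_\xi$, and put
\[
r(\xi)=\rho^3(\xi)\,\rho^3(\C^{4N})^{-1}-1\in\tKO_G(S^{m+1})_2 .
\]
Thom classes are multiplicative, and products of reduced classes on a sphere vanish. So $r$ is an additive function of the reduced class $[\xi]\in\widetilde K(S^{m+1})$. Applying $\psi^3$ to the equation defining $d'$ gives $\psi^3d'=d'(1+\pi^*r(\xi))$. Over a point this says that $\psi^3d(X)=d(X)$. The product of a reduced class on $Y$ with a reduced class pulled back by $\pi$ is zero. Hence
\begin{equation}\label{eq:psi}
(\psi^3-1)\delta'=\pi^*r(\xi).
\end{equation}

We claim that $r(\xi)_-=(\psi^3-1)w$ for some $w\in\tKO(S^{m+1})_2$. If $m\equiv0\pmod 8$, then $[\xi]=0$ and we take $w=0$. Otherwise $m+1=4s$ with $s$ odd. Then $\psi^3-1$ acts on $\tKO(S^{4s})_2\cong\Z_2$ by $3^{2s}-1$, which is $8$ times a unit. The class $\overline{\delta'}$ equals $1$ on $F$, so $\overline{\delta'}-1$ is in the image of $\pi^*$. By \eqref{eq:psi} and the injectivity of $\pi^*$, the class $\overline{r(\xi)}$ is divisible by $8$. On the other hand, Adams's formula for $\rho^3$ on spheres \cite[Section~5]{Ada65} gives
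\[
\overline{r(\xi)}=\pm(3^{2s}-1)\frac{B_{2s}}{4s}\,[\xi]_\R ,
\]
where $B_{2s}$ is the Bernoulli number and $[\xi]_\R$ is the realification. The coefficient is a $2$-adic unit, because $s$ is odd and $B_{2s}$ has valuation $-1$. Realification $\widetilde K(S^{4s})\to\tKO(S^{4s})$ is an isomorphism for odd $s$. So $[\xi]$ is divisible by $8$, and hence so is $r(\xi)_-$. This proves the claim.

By \eqref{eq:psi} and the claim, $y'=-\delta'_-+\pi^*w$ is a $\psi^3$-invariant extension of $y(E_X)$ to $Y$. Since $\psi^3$ is a ring homomorphism, $\Lambda(y')$ is a $\psi^3$-invariant extension of $z$. Lift it to a class $\zeta\in\widetilde J^0(Y)$.

Now $\zeta|_F$ and the $J$-class of $\kappa\circ\mathrm{ev}$ on $F$ are two lifts of $z$. Their difference comes from $\tKO{}^{-1}(F)_2$, so it is killed by $\beta_0^*$. The class $\zeta|_F$ is also killed by $\beta_0^*$, since it extends over $Y$. Therefore $\vartheta(\beta)$ maps to zero in $\pi_mJ$.
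\end{proof}

\subsection{Periodic elements}
The next two lemmas are classical; see \cite{Ada66,CN86}. We include proofs, since the first is needed after only four suspensions.

\begin{lem}\label{lem:Adams}
There is a map of spaces $A\colon\Sigma^{12}P\to\Sigma^4P$ inducing an isomorphism in complex $K$-theory.
\end{lem}

\begin{proof}
By \cite{Tod62}, the element $\alpha$ of order two in $\pi_{12}(S^5)\cong\Z/30$ stabilizes to $120\sigma\in\pi_7^s\cong\Z/240$, and $\pi_{13}(S^5)\cong\Z/2$ injects into $\pi_8^s\cong(\Z/2)^2$. Extend $\alpha$ to a map $\bar\alpha\colon\Sigma^{11}P=S^{12}\cup_2e^{13}\to S^5$. Let $[2]$ be the self-map of $S^5$ of degree two.

The element $[2]\circ\alpha$ has order at most two and is stably zero, so it is zero. Hence $[2]\circ\bar\alpha=x\circ\pi$, where $\pi$ collapses the bottom cell and $x\in\pi_{13}(S^5)$. Twice the identity of the Moore spectrum is the composite of $\pi$, $\eta$, and the inclusion of the bottom cell. So stably $x\pi=2\bar\alpha=120\sigma\eta\pi=0$. Thus $x$ is stably divisible by two, and therefore $x=0$.

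A nullhomotopy of $[2]\circ\bar\alpha$ gives a map $A\colon\Sigma^{12}P\to S^5\cup_2e^6$. Its composite with the inclusion of the bottom cell and the collapse to the top cell is stably $120\sigma$, which has complex $e$-invariant $1/2$. Any map with this property is a $K$-theory isomorphism \cite[Lemma~12.5]{Ada66}.
\end{proof}

\begin{lem}\label{lem:J}
Let $\mu\in\pi^s_{8a+1}$ have nonzero image in $\pi_*KO$. Then $\eta\mu$ has nonzero image in $\pi_*KO$, and $\eta^2\mu$ and $\sigma\mu$ have nonzero images in $\pi_*J$.
\end{lem}

\begin{proof}
The first statement follows from the ring structure of $\pi_*KO$. If $\eta^2\mu$ vanished in $\pi_*J$, then $\eta\mu$ would extend to a $J$-class on $S^{8a+2}\cup_\eta e^{8a+4}=\Sigma^{8a}\C P^2$. This would give a nonzero $\psi^3$-invariant element of $\tKO(\Sigma^{8a}\C P^2)_2\cong\Z_2$. But $\psi^3$ acts on that group by $3^{4a+2}$.

The $e$-invariant of $\sigma$ generates $\pi_7J\cong\Z/16$. So $\sigma$ maps to $\partial x$, where $x$ generates $(\pi_8KO)_2$ and $\partial$ is the connecting map. Then $\sigma\mu$ maps to $\partial(x\mu)$, and $x\mu$ is the nonzero element of $\pi_{8a+9}KO\cong\Z/2$. Since $\psi^3-1$ vanishes on this group, $\partial(x\mu)\neq0$.
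\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $a\geq0$, compose suspensions of $A$ to get $A^a\colon\Sigma^{8a+4}P\to\Sigma^4P$, with $A^0=\mathrm{id}$. Let $i$ be the inclusion of the bottom cell $S^{8a+5}$ of the source. It has order two. Let $\tilde\eta\in\pi_{8a+7}(\Sigma^{8a+4}P)\cong\Z/4$ be a generator, so that $2\tilde\eta=i\eta^2$; these groups are in the stable range. Using $\pi_m(C)\cong\pi_{m+4}(\Sigma^4P)$, define
\[
\beta_{8a+1}=A^ai,\qquad\beta_{8a+2}=A^ai\eta,\qquad\beta_{8a+3}=A^a\tilde\eta ,
\]
where $\beta_m\in\pi_m(C)$. For $a\geq1$, the suspended Hopf map $\sigma\colon S^{8a+8}\to S^{8a+1}$ is defined, and we put $\beta_{8a+8}=\beta_{8a+1}\circ\sigma$. The order of $\beta_m$ divides four if $m\equiv3\pmod 8$, and divides two otherwise. Let $T_k$ be generated by
\[
H_*\beta_{k+1}\in\pi_{k+1}B\cD=\pi_k\cD .
\]
This defines $T_k$ for exactly the values of $k$ in the theorem.

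Put $\mu=\vartheta(\beta_{8a+1})=\kappa A^ai$. By Lemma~\ref{lem:Adams}, the class $(\kappa A^a)^*(1)\in\tKO(\Sigma^{8a}P)\cong\Z/4$ has nonzero complexification in $\widetilde K(\Sigma^{8a}P)\cong\Z/2$. So it is a generator, and it is nonzero on the bottom cell. Thus $\mu$ has nonzero image in $\pi_{8a+1}KO$. Moreover,
\[
\vartheta(\beta_{8a+2})=\eta\mu,\qquad\vartheta(2\beta_{8a+3})=\eta^2\mu,\qquad\vartheta(\beta_{8a+8})=\sigma\mu .
\]

Let $\beta$ be one of $\beta_{8a+1}$, $\beta_{8a+2}$, $2\beta_{8a+3}$, $\beta_{8a+8}$. We claim that $\beta^*E_X$ is a nontrivial smooth bundle with no fiberwise psc metric. For the first two elements, this follows from Lemma~\ref{lem:J} and Proposition~\ref{prop:obstruction}(i). For the other two we use part (ii). For $2\beta_{8a+3}$, take $F=F_n$ with $n$ large. Its reduced $KO$-groups are finite, while $\tKO{}^{-1}(S^{8a+3})\cong\Z$, so the hypothesis holds. For $\beta_{8a+8}$, take $F=S^{8a+1}$ and $\beta_0=\sigma$, which acts as zero on $\pi_*KO$. This proves the claim.

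Nontriviality of these bundles shows that $T_k$ has the stated order and injects into $\pi_k\Diff(X)$. Its image in $\pi_k\Homeo(X)$ is trivial, because $\Homeo_\partial(D^4)$ is contractible by the Alexander trick.

Finally, let $g\in\cR_+(X)$, and let $\gamma\colon S^k\to\cD$ represent the element of order two in $T_k$. It is a clutching function for one of the bundles $\beta^*E_X$ above. If $\gamma^*g$ were nullhomotopic in $\cR_+(X)$, then $g$ over one hemisphere and the nullhomotopy over the other would define a fiberwise psc metric on this bundle. This contradicts the claim. So the orbit map is injective on $T_k$.
\end{proof}

\subsection{Homology of $B\Diff_\partial(D^4)$}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Take a bundle with structure group $\cD$ over a connected finite complex $B$. The monopole class of the associated family of spheres is represented with quaternionic bundles of even rank, whose complex determinants are canonically trivial. So the degree is defined with no assumption on $B$ or on the index. This gives a natural class $\Lambda(y)\in\tKO(B)_2$. Over $F_n$ it agrees with the earlier one, since $H^1(F_n;\Z)=0$, and so it equals $z$ there.

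The total Stiefel--Whitney class is a homomorphism from $\tKO(B)$ to a finite $2$-group, so it extends to $\tKO(B)_2$. The classes $w_i(\Lambda(y))$ are therefore characteristic classes of $\cD$-bundles over finite complexes, and on each $F_n$ they equal $w_i(z)$. Stiefel--Whitney classes generate $H^*(BO;\F_2)$. Hence a class in $H_*(C;\F_2)$ that dies in $B\cD$ also dies under $z\colon C\to BO$.

The composite
\[
\Omega^2S^3=\Omega^2\Sigma^2\R P^1\longrightarrow\Omega^4\Sigma^4P\simeq C\overset{z}{\longrightarrow}BO
\]
is the double loop map extending the generator of $\pi_1BO$. By Mahowald's theorem \cite{Mah79}, its Thom spectrum is $H\F_2$. The induced map $H\F_2\to MO$ is split by the Thom class. By the Thom isomorphism, the composite above is injective in mod $2$ homology. Therefore the $H$-map $\Omega^2S^3\to B\cD$ is injective in mod $2$ homology too. Since $H_*(\Omega^2S^3;\F_2)$ is polynomial on generators of degrees $2^r-1$, the theorem follows.
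\end{proof}

\end{document}
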